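\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}
\allowdisplaybreaks
\begin{document}
\title{Irregularities of distribution and size of sets of directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D_\Omega(N)$ be the least discrepancy of $N$ points in the unit square with respect to the rectangles whose directions lie in a set $\Omega$. If $\Omega$ contains an interval and is not dense, we show that
\[
c_1N^{1/5}\leqslant D_\Omega(N)\leqslant c_2N^{1/5}.
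\]
If $\Omega$ has upper Minkowski dimension $s<1$, we show that
\[
D_\Omega(N)\leqslant c_\varepsilon N^{\min\{s/(2s+2),\,1/5\}+\varepsilon},
\]
and that this exponent is best possible for every $s$. For lacunary sequences we determine $D_\Omega(N)$ up to a factor $(\log\log N)^2$. The lower bounds come from the Cassels--Montgomery lemma, applied to a long rectangle of frequencies placed under a positive combination of rotated Fourier transforms. The upper bounds come from sliding the columns of a grid.
\end{abstract}
\maketitle

\section{Introduction}

In 1954 K. Roth \cite{roth} showed that finite subsets of $U=[0,1]^2$ cannot be too evenly distributed with respect to axis-parallel rectangles. The size of the unavoidable error turned out to depend strongly on the rotations that are allowed.

The direction of a rectangle is an angle modulo $\pi/2$. Given a nonempty set $\Omega\subset\R/\frac\pi2\Z$, let $\mathcal R_\Omega$ be the family of closed rectangles $R\subset U$ with direction in $\Omega$. The \emph{directional discrepancy} is
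\[
D_\Omega(N)=\inf_{\mathcal P_N}\ \sup_{R\in\mathcal R_\Omega}\bigl|\card(\mathcal P_N\cap R)-N|R|\bigr|,
\]
where $\mathcal P_N$ runs over the sets of $N$ points in $U$.

Throughout, $N\geqslant3$. The letter $c$ denotes a positive constant, not always the same, which never depends on $N$. We write $A\approx B$ when $A/B$ lies between two such constants.

The two extreme cases are classical.

\begin{theorem}\label{classical}
If $\Omega$ is finite, then $D_\Omega(N)\approx\log N$. If $\Omega$ contains all directions, then $D_\Omega(N)\approx N^{1/4}$.
\end{theorem}

The logarithmic lower bound is due to W. Schmidt \cite{schmidt}, and holds for every $\Omega$. For the matching upper bound see \cite{CT}. The second statement is due to J. Beck (\cite{beck}, \cite{BC}), apart from a factor $\log^{1/2}N$ in the upper bound, which G. Smirnov \cite{smirnov} has recently removed.

\medskip

D. Bilyk, X. Ma, J. Pipher and C. Spencer \cite{BMPS1} asked what happens between these extremes: how the geometry of $\Omega$ affects $D_\Omega(N)$, and where logarithmic growth gives way to polynomial growth. Using rotated lattices, they obtained the following estimates (\cite{BMPS1}, \cite{BMPS2}).

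\begin{theorem}\label{bmps}
If $\Omega$ is a lacunary sequence, then $D_\Omega(N)\leqslant c\log^3N$. If $\Omega$ has upper Minkowski dimension $s<1$, then $D_\Omega(N)\leqslant c_\varepsilon N^{s/(s+1)+\varepsilon}$ for every $\varepsilon>0$.
\end{theorem}

The second bound improves on $N^{1/4}$ only for $s<1/3$. In the opposite direction, D. Bilyk and M. Mastrianni \cite{BM} proved the following result.

\begin{theorem}\label{bm}
If $\Omega$ is an interval of positive length, then $D_\Omega(N)\geqslant cN^{1/5}$.
\end{theorem}

This left the exponent for an interval between $1/5$ and $1/4$. They also pointed to sequences of directions and to sets of given dimension as cases to be understood. T. Beretti \cite{beretti} settled the mean square problem for intervals of rotations, but upper bounds in mean square do not control the supremum.

\medskip

The exponent $1/5$ goes back to L. Brandolini and G. Travaglini \cite{BT}, who studied translates and dilates of a convex body. Their idea, which is also behind Theorem \ref{bm}, is to place a positive combination of long rotated rectangles under an anisotropic averaged Fourier transform, and to apply the Cassels--Montgomery lemma to each rectangle. The eccentricity balances the directions of slow decay against those of fast decay. The bounds are then matched by grids with the same eccentricity, such as $N^{3/5}\times N^{2/5}$.

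We use this idea with the roles exchanged. One long rectangle of frequencies is placed under a positive combination of rotated Fourier transforms, with coefficients adapted to the gaps of $\Omega$. The grids need a modification, since a line through many grid points produces a large error. We slide each column separately, and choose the displacements with the help of the recent solution of the Koml\'os problem.

As a result we find the exact order for an interval and the best possible exponent for every Minkowski dimension. The exponent increases up to dimension $2/3$ and is constant from there on. We also find the correct power of $\log N$ for lacunary sequences.

\section{Main results}

All statements are collected in this section and proved in the following two. We begin with a special case of Theorems \ref{lower} and \ref{upper}, which shows that Theorem \ref{bm} is sharp.

\begin{theorem}\label{interval}
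If $\Omega$ contains an interval and is not dense, then $D_\Omega(N)\approx N^{1/5}$.
\end{theorem}

We measure a general set in two ways.

\begin{definition}
For a subset $E$ of a line or a circle, $\NN(E,\delta)$ is the least cardinality of a set $E'\subset E$ such that every point of $E$ is within distance $\delta$ of $E'$. The upper Minkowski dimension of $E$ is $\limsup_{\delta\to0}\log\NN(E,\delta)/\log(1/\delta)$. For $\theta_0\in\overline\Omega$ and $\ell>0$ we set
\[
\mathcal I(\theta_0,\ell)=\int_\R\frac{\dist(\theta_0+\phi,\Omega)}{(\ell+|\phi|)^4}\,d\phi,
\]
where the distance is taken in $\R/\frac\pi2\Z$.
\end{definition}

\begin{theorem}\label{lower}
There is an absolute constant $c$ such that, for every $\Omega$, every $\theta_0\in\overline\Omega$ and every $N^{-1}\leqslant\ell\leqslant1$,
\begin{equation}\label{eqlower}
D_\Omega(N)^{-2}\leqslant c\left((N\ell)^{-1/2}+\ell^2\,\mathcal I(\theta_0,\ell)\right).
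\end{equation}
\end{theorem}

\begin{theorem}\label{upper}
\textup{a)} If $\Omega$ is not dense, then $D_\Omega(N)\leqslant cN^{1/5}$.

\textup{b)} Let $0<s<1$ and assume that $\NN(\Omega,\delta)\leqslant A\delta^{-s}$ for $0<\delta\leqslant1$. Then
\[
D_\Omega(N)\leqslant cN^{s/(2s+2)}.
\]
\end{theorem}

For dense $\Omega$ we have $\mathcal I=0$, and \eqref{eqlower} with $\ell=1$ gives back Beck's lower bound. Hence no set of directions has an exponent strictly between $1/5$ and $1/4$. Both parts of Theorem \ref{upper} are attained by explicit sequences.

\begin{theorem}\label{sharp}
Let $0<s<1$, let $\kappa=1/s-1$, and let
\[
\Omega_s=\{\pm m^{-\kappa}:m=1,2,\ldots\},
\]
so that $\NN(\Omega_s,\delta)\approx\delta^{-s}$. Then
\[
D_{\Omega_s}(N)\approx
\begin{cases}
N^{s/(2s+2)}&\text{if }0<s<2/3,\\
N^{1/5}&\text{if }2/3<s<1.
\end{cases}
\]
If $s=2/3$, then $c_1N^{1/5}(\log N)^{-1/10}\leqslant D_{\Omega_s}(N)\leqslant c_2N^{1/5}$.
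\end{theorem}

For instance, the directions $\pm1/m$ give exactly the order $N^{1/6}$, while the directions $\pm m^{-1/3}$ are as bad as a whole interval. Theorems \ref{upper} and \ref{sharp} immediately give the following.

\begin{corollary}\label{exponent}
Let $0\leqslant s<1$. As $\Omega$ runs over the sets of upper Minkowski dimension $s$,
\[
\max_\Omega\ \limsup_{N\to\infty}\frac{\log D_\Omega(N)}{\log N}=\min\left\{\frac{s}{2s+2},\frac15\right\}.
\]
\end{corollary}

\begin{remark}
The maximum cannot be dropped. Sets of slopes with uniformly bounded partial quotients have dimension arbitrarily close to $1$, and a lattice gives them logarithmic discrepancy. We do not determine $D_\Omega(N)$ for individual self-similar sets such as the middle third Cantor set.
\end{remark}

Our last result concerns very thin sets.

\begin{theorem}\label{thin}
Assume that $\Omega$ is not dense and let $k=\NN(\Omega,1/N)+2$. Then
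\[
D_\Omega(N)\leqslant c\left(\log N\,\log k+k\log^2k\right).
\]
\end{theorem}

For a lacunary sequence $k\leqslant c\log N$. Together with Schmidt's bound this gives
\[
c_1\log N\leqslant D_\Omega(N)\leqslant c_2\log N\,(\log\log N)^2 ,
\]
in place of the bound $\log^3N$ in Theorem \ref{bmps}.

\section{Estimates of sawtooth sums}

Let $\psi(t)=\{t\}-\frac12$, let $\T=\R/\Z$, and let $\|t\|$ be the distance from $t$ to $\Z$. Fix $n=2^p\geqslant2$. For a nonempty $E\subset\T$ and $u=(u_0,\ldots,u_{n-1})\in\R^n$ define
\[
B(E,u)=\sup_{\alpha\in E,\ \beta\in\T,\ I}\Bigl|\sum_{j\in I}\psi(\alpha j+\beta+u_j)\Bigr|,\qquad B(E)=\inf_uB(E,u),
\]
where $I$ runs over the intervals of integers in $[0,n)$. Clearly $\frac12\leqslant B(E)\leqslant\frac n2$. In the applications $E$ is a set of slopes and $u_j$ is the displacement of the $j$-th column. Constants in this section depend at most on the parameter $s$.

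\subsection{Signs and slabs}

The next lemma comes from the proof of the Koml\'os conjecture by Guo, Fang and Lu, as simplified by S. R. Karingula and S. Lovett \cite{KL}. They work with finitely supported distributions, so we repeat their argument for densities.

\begin{lemma}\label{komlos}
Let $f$ be a Borel probability density on $\R^n\times\{0,1\}^l$, with finite first moment and barycenter $z_0\in\R^{n+l}$. Let $v_1,\ldots,v_m\in\R^n\times\{0\}$ satisfy
\[
\|f(\cdot+6v_i)-f\|_1\leqslant2/3 .
\]
Then there are signs $\varepsilon_i=\pm1$ such that $z_0+\sum_i\varepsilon_iv_i$ lies in the convex hull of $\{f>0\}$.
\end{lemma}

\begin{proof}
We use induction on $m$, for all $l$ at once. In finite dimension the barycenter belongs to the convex hull of any set of full measure, which is the case $m=0$. For $m\geqslant1$ let $v=3v_m$ and
\[
g(x,0)=\tfrac12\max\{f(x+v),f(x-v)\},\qquad g(x,1)=\tfrac12\min\{f(x+v),f(x-v)\}.
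\]
This is a probability density with barycenter $(z_0,t)$, where
\[
t=\tfrac12\left(1-\tfrac12\|f(\cdot+v)-f(\cdot-v)\|_1\right)\geqslant\tfrac13 .
\]
Sorting pairs of numbers does not increase their $\ell^1$ distance. Hence $g$ satisfies the hypothesis for the vectors $(v_i,0)$, $i<m$. We obtain signs such that, with $z=z_0+\sum_{i<m}\varepsilon_iv_i$, the point $(z,t)$ is a convex combination of points of $\{g>0\}$.

The points $(x,1)$ in this combination have total weight $t$, and for them both $x+v$ and $x-v$ lie in $\{f>0\}$. For the points $(x,0)$ at least one of the two does. So there is $|a|\leqslant1-t$ such that $z+(a+a')v$ lies in the convex hull of $\{f>0\}$ for all $|a'|\leqslant t$. Since $|a|\leqslant2/3$ and $t\geqslant1/3$, we can arrange $a+a'=1/3$ or $a+a'=-1/3$.
\end{proof}

We apply this to an intersection of slabs. The estimate of the Fisher information below is a coordinatewise version of one in \cite[\S2]{smirnov}, with a different proof.

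\begin{lemma}\label{slabs}
Let $a_1,\ldots,a_R\in\R^n\setminus\{0\}$, let $\Delta_1,\ldots,\Delta_R>0$, and let $\Lambda\geqslant1$. Assume that for every coordinate $j$
\begin{equation}\label{cost}
\sum_{r=1}^R\frac{a_{r,j}^2}{\Delta_r^2}\exp\left(-\frac{\Delta_r^2}{|a_r|^2}\right)\leqslant\Lambda .
\end{equation}
Then there is $\varepsilon\in\{-1,1\}^n$ such that $|a_r\cdot\varepsilon|\leqslant c\sqrt\Lambda\,\Delta_r$ for every $r$.
\end{lemma}

\begin{proof}
Let $b_r=a_r/\Delta_r$ and $\zeta(t)=\bigl(1-(|t|-2)_+^3\bigr)_+^3$. The function $\zeta$ is even, log-concave and $\mathcal C^2$. It equals $1$ on $[-2,2]$, and $\zeta,\zeta',\zeta''$ vanish outside $(-3,3)$. On $(-3,3)$ write $\zeta=e^{-W}$; then $0\leqslant\zeta W''\leqslant c$. Consider the probability density
\[
F(x)=Z^{-1}e^{-|x|^2/2}\prod_r\zeta(b_r\cdot x).
\]
We have $\int\partial_j^2F=0$, and $\partial_jF=\partial_j^2F=0$ where $F=0$. Therefore
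\begin{equation}\label{fisher}
\int_{\{F>0\}}\frac{(\partial_jF)^2}{F}=-\int_{\{F>0\}}F\,\partial_j^2\log F=1+\sum_rb_{r,j}^2\int_{\{F>0\}}W''(b_r\cdot x)F(x)\,dx .
\end{equation}
Let $\sigma=|b_r|$. Under $F$ the variable $b_r\cdot x$ has density $\zeta(t)e^{-t^2/(2\sigma^2)}h(t)$, where $h$ is a marginal of an even log-concave function. Such marginals are even and log-concave by Pr\'ekopa's theorem \cite{prekopa}, so $h$ is nonincreasing in $|t|$. The last integral in \eqref{fisher} is thus at most
\[
c\,h(2)\int_2^3e^{-t^2/(2\sigma^2)}dt\leqslant c\,e^{-2/\sigma^2}\int_0^1e^{-t^2/(2\sigma^2)}h(t)\,dt\leqslant c\,e^{-2/\sigma^2}.
\]
By \eqref{cost}, \eqref{fisher} and the Cauchy--Schwarz inequality, $\|\partial_jF\|_1\leqslant c_0\sqrt\Lambda$.

Let $\tau=9c_0\sqrt\Lambda$. The density $f(x)=\tau^{-n}F(x/\tau)$ is even, and it satisfies the hypothesis of Lemma \ref{komlos} for the coordinate vectors. It vanishes outside the convex set $\{x:|b_r\cdot x|\leqslant3\tau\text{ for all }r\}$. Hence this set contains a vector of signs.
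\end{proof}

\subsection{Sets of slopes with polynomial covering numbers}

\begin{proposition}\label{poly}
Let $0<s\leqslant1$ and $M\geqslant1$. If $\NN(E,\delta)\leqslant M\delta^{-s}$ for $0<\delta\leqslant1$, then
\[
B(E)\leqslant c\,(Mn^{2s})^{1/(2s+2)}.
\]
\end{proposition}

The displacements are chosen one binary digit at a time, in the spirit of Beck's transference principle (see \cite{BC}). Each digit is found by chaining, with thresholds that peak at a critical scale as in \cite{matousek} and \cite{smirnov}. The sizes of the links are controlled by the equidistribution obtained at the previous digit.

\begin{proof}
Let $S=(Mn^{2s})^{1/(s+1)}$, so that $S\geqslant n^s$. It is enough to prove that
\begin{equation}\label{recursion}
B(E)\leqslant\tfrac34B(2E)+c\sqrt S .
\end{equation}
Indeed, $2E$ satisfies the hypothesis with $2^sM$ in place of $M$, and this multiplies $\sqrt S$ by at most $2^{1/4}$. Since $\frac34\,2^{1/4}<1$ and $B(2^mE)\leqslant n/2$, iterating \eqref{recursion} gives the result.

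Let $H=B(2E)+1$ and choose $u\in[0,1)^n$ with $B(2E,u)\leqslant H$. The characteristic function of the arc $[t_0,t_0+\eta)\subset\T$ is $\eta+\psi(t-t_0-\eta)-\psi(t-t_0)$. Hence, for $\alpha\in E$, $\beta\in\T$, $\eta>0$ and every interval $I$,
\begin{equation}\label{equi}
\card\{j\in I:\|2\alpha j+\beta+u_j\|\leqslant\eta\}\leqslant2\eta\card I+2H .
\end{equation}

Let $\Psi(t)=1$ if $\{t\}<\frac12$ and $\Psi(t)=-1$ otherwise, so that $\psi(t)=\frac12\psi(2t)-\frac14\Psi(t)$. Given signs $\varepsilon_j$, set $u_j'=u_j/2+(1-\varepsilon_j)/4$. Then
\[
\psi(\alpha j+\beta+u_j')=\tfrac12\psi(2\alpha j+2\beta+u_j)-\tfrac14\varepsilon_j\Psi(\alpha j+\beta+u_j/2).
\]
For a dyadic interval $I\subset[0,n)$ with first element $j_I$, let $v(I,\alpha,\beta)\in\R^n$ have entries
\[
\chi_I(j)\,\Psi\bigl(\alpha(j-j_I)+\beta+u_j/2\bigr).
\]
Every interval is a disjoint union of dyadic intervals, at most two of each length. Therefore
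\begin{equation}\label{halving}
B(E)\leqslant\frac H2+\frac12\sum_{i=0}^p\ \max_{\card I=2^i,\ \alpha\in E,\ \beta\in\T}|\varepsilon\cdot v(I,\alpha,\beta)| .
\end{equation}

Let $V$ be the set of all the vectors $v(I,\alpha,\beta)$. For fixed $I$, the vector is constant on each cell, edge and vertex of an arrangement of at most $cn^2$ lines in the square $0\leqslant\alpha,\beta<1$. Hence $\card V\leqslant cn^5$. We call \emph{short} a difference of two elements of $V\cup\{0\}$ having at most $14H$ nonzero entries. There are at most $cn^{10}$ short vectors.

We now build the chains. For each $m\geqslant0$ choose $E_m\subset E$, with at most $M2^{ms}$ points, such that every point of $E$ is within $2^{-m}$ of $E_m$. For $0\leqslant h\leqslant i\leqslant p$ let
\[
G_{i,h}=E_{i+h}\times(2^{-h}\Z/\Z).
\]
If $h\geqslant1$, assign to each $(\alpha,\beta)\in G_{i,h}$ a parent $(\alpha',\beta')\in G_{i,h-1}$ with $\|\alpha-\alpha'\|\leqslant2^{1-i-h}$ and $\|\beta-\beta'\|\leqslant2^{-h}$. The \emph{links of type $(i,h)$} are the vectors
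\[
v(I,\alpha,\beta)-v(I,\alpha',\beta'),\qquad \card I=2^i,\quad(\alpha,\beta)\in G_{i,h},
\]
where the second term is omitted if $h=0$. Their entries have modulus at most $2$. On $I$ the two arguments of $\Psi$ differ by at most $3\cdot2^{-h}$ modulo $1$. So the $j$-th entry can be nonzero only if $j\in I$ and
\begin{equation}\label{near}
\dist\bigl(\alpha(j-j_I)+\beta+u_j/2,\ \tfrac12\Z\bigr)\leqslant3\cdot2^{-h},
\end{equation}
a condition which is automatic for $h=0$. This has two consequences.
\begin{itemize}
\item[(i)] By \eqref{equi}, a link of type $(i,h)$ has at most $12\cdot2^{i-h}+2H$ nonzero entries. In particular it is short if $2^{i-h}\leqslant H$.
\item[(ii)] For fixed $i$, $j$ and $\alpha$, the interval $I$ is determined, and at most $14$ values $\beta\in2^{-h}\Z/\Z$ satisfy \eqref{near}. So at most $14M2^{(i+h)s}$ links of type $(i,h)$ have a nonzero $j$-th entry.
\end{itemize}
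Let $\card I=2^i$, $\alpha\in E$ and $\beta\in\T$. Approximate $(\alpha,\beta)$ by a point of $G_{i,i}$, with errors at most $4^{-i}$ and $2^{-i}$. The argument used for (i) shows that this changes $v(I,\alpha,\beta)$ by a short vector. Following the parents, we see that $v(I,\alpha,\beta)$ is the sum of a short vector and of one link of each type $(i,h)$, $0\leqslant h\leqslant i$.

We apply Lemma \ref{slabs} to the nonzero short vectors and to the nonzero links with $2^{i-h}>H$. A short vector has $|a|^2\leqslant56H$, and we give it the threshold
\[
\Delta_*=(560H\log n)^{1/2}.
\]
Each of these contributes at most $n^{-10}$ to the sum \eqref{cost}, so together they contribute at most $c$.

For a type $(i,h)$ with $2^{i-h}>H$ put
\[
x=2^{i-h}/S,\qquad y=2^i/n,\qquad\lambda=\lambda_{i,h}=\bigl(y\min\{x,1/x\}\bigr)^{s/8}\leqslant1,
\]
and give its links the threshold $\lambda\sqrt S$. Different types give different pairs $(x,y)$. Both variables run over geometric progressions of ratio $2$, and $y\leqslant1$. Hence
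\begin{equation}\label{sumlambda}
\sum_{i,h}\lambda_{i,h}\leqslant c .
\end{equation}
By (i), these links satisfy $|a|^2\leqslant56xS$. The definition of $S$ gives $M2^{(i+h)s}=Sy^{2s}x^{-s}$. So, by (ii), the links of type $(i,h)$ contribute to \eqref{cost} at most
\[
56\,y^{2s}x^{-s}\lambda^{-2}\exp\left(-\frac{\lambda^2}{56x}\right).
\]
If $x\geqslant1$, this is at most $56\lambda^6$. If $x<1$, the inequality $e^{-z}\leqslant z^{-2}$ bounds it by $56^3y^{2s}x^{2-s}\lambda^{-6}\leqslant56^3\lambda^2$. By \eqref{sumlambda}, condition \eqref{cost} holds with $\Lambda=c$.

With the signs given by Lemma \ref{slabs}, the sum over $i$ in \eqref{halving} is at most
\[
c\sqrt S\sum_{i,h}\lambda_{i,h}+c(p+1)(p+2)\Delta_*\leqslant c\sqrt S+c\sqrt H\log^{5/2}n\leqslant\frac H2+c\sqrt S .
\]
In the last step we used $\log^5n\leqslant cn^{s/2}\leqslant c\sqrt S$. This proves \eqref{recursion}.
\end{proof}

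\subsection{Finite sets of slopes}

When $E$ is very small, linear displacements do better. The nested intervals below follow the method of Y. Peres and W. Schlag \cite{PS}, which was used in \cite{BMPS2} to exclude large partial quotients. A random choice allows us to control their sum as well.

\begin{proposition}\label{finite}
If $E$ has at most $k$ points, $k\geqslant2$, then there is $\gamma$ such that $u_j=\gamma j$ satisfies
\[
B(E,u)\leqslant c\left(\log n\,\log k+k\log^2k\right).
\]
\end{proposition}

\begin{proof}
Let $x$ be irrational, with partial quotients $a_\nu$ and convergents $p_\nu/q_\nu$. The Denjoy--Koksma inequality \cite[Ch. VI]{herman} gives $|\sum_{0\leqslant j<q_\nu}\psi(jx+\beta)|\leqslant2$ for every $\beta$. An interval $I$ of at most $n$ integers splits greedily into blocks of lengths $q_\nu\leqslant n$, with at most $a_{\nu+1}$ blocks for each $\nu$. Hence
\begin{equation}\label{ostrowski}
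\Bigl|\sum_{j\in I}\psi(jx+\beta)\Bigr|\leqslant2\sum_{q_\nu\leqslant n}a_{\nu+1}.
\end{equation}

Regard $E$ as a subset of $[0,1)$. For $\alpha\in E$ and integers $t,v\geqslant0$, let $A^\alpha_{t,v}$ be the union of the half-open dyadic intervals of length $2^{-t-v}$ that contain a point $\gamma$ for which $\alpha+\gamma$ is within $2^{-t-v}$ of a fraction whose denominator satisfies $2^t\leqslant q^2<2^{t+1}$. These fractions are more than $2^{-t-1}$ apart. So $A^\alpha_{t,v}$ has density at most $21\cdot2^{-v}$ in every dyadic interval of length at least $2^{-t}$. Since $|x-p_\nu/q_\nu|<1/(a_{\nu+1}q_\nu^2)$, for irrational $x=\alpha+\gamma$ we have
\begin{equation}\label{detect}
2^t\leqslant q_\nu^2<2^{t+1}\ \text{ and }\ a_{\nu+1}\geqslant2^v\quad\Longrightarrow\quad\gamma\in A^\alpha_{t,v}.
\end{equation}

Let $b$ be the least positive integer with $2^b\geqslant336kb$. Then $10\leqslant b\leqslant c\log k$ and $2^b\leqslant ck\log k$. Dyadic intervals of length $2^{-ib}$ are said to be of generation $i$. For $i\geqslant0$ define
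\[
Z_i=\bigcup_{\alpha\in E}\ \bigcup_{ib\leqslant t<(i+1)b}A^\alpha_{t,b},\qquad
X_i^\alpha=\min\Bigl\{1,\sum_{ib\leqslant t<(i+1)b}\ \sum_{0\leqslant v<b}2^{v-b}\chi_{A^\alpha_{t,v}}\Bigr\}.
\]
Both $\chi_{Z_i}$ and $X_i^\alpha$ are constant on the intervals of generation $i+2$. On an interval of generation $i$ their means are at most $1/16$ and $21b^22^{-b}$ respectively.

Suppose that $\gamma\notin Z_i$ and that $x=\alpha+\gamma$ is irrational. We claim that
\begin{equation}\label{block}
\sum_{2^{ib}\leqslant q_\nu^2<2^{(i+1)b}}a_{\nu+1}\leqslant4\cdot2^bX_i^\alpha(\gamma).
\end{equation}
By \eqref{detect} every term is less than $2^b$. Since $q_{\nu+2}\geqslant2q_\nu$, at most two indices $\nu$ correspond to each $t$. Using \eqref{detect} again, the left side is at most $4\sum_t\sum_{v<b}2^v\chi_{A^\alpha_{t,v}}(\gamma)$. Moreover, every term but the last is at most $q_{\nu+1}/q_\nu\leqslant2^{b/2}$, so the left side is also at most $2b\,2^{b/2}+2^b\leqslant2\cdot2^b$. This proves \eqref{block}.

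Call an interval of generation $i$ \emph{good} if it misses $Z_0,\ldots,Z_{i-2}$ and if $Z_{i-1}$ has density at most $1/4$ in it, with $Z_{-1}=\emptyset$. Consider the subintervals of generation $i+1$ of a good interval. At most a quarter of them meet $Z_{i-1}$, and in at most a quarter of them $Z_i$ has density above $1/4$. So at least half are good.

Let $m=\lfloor2p/b\rfloor$ and $J_0=[0,1)$. Choose $J_1\supset\cdots\supset J_{m+2}$ successively, each uniformly among the good subintervals of the next generation. The value of $X_i^\alpha$ is determined by $J_{i+2}$. Given $J_0,\ldots,J_i$, its expectation is at most $84b^22^{-b}$. As $e^X\leqslant1+2X$ on $[0,1]$, successive conditioning gives
\[
\mathbb E\exp\Bigl(\sum_{i\leqslant m,\ i\text{ even}}X_i^\alpha\Bigr)\leqslant\exp\bigl(168(m+1)b^22^{-b}\bigr),
\]
and the same holds for odd $i$. Add these inequalities over $\alpha\in E$ and over the two parities. We find an outcome for which
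\[
\sum_{i\leqslant m}X_i^\alpha\leqslant2\log(2k)+336(m+1)b^22^{-b}\qquad\text{for every }\alpha\in E .
\]
Take $\gamma\in J_{m+2}$ with every $\alpha+\gamma$ irrational. Then $\gamma\notin Z_0\cup\cdots\cup Z_m$, and $n^2<2^{(m+1)b}$. By \eqref{ostrowski} and \eqref{block},
\[
B(E,u)\leqslant c\left(2^b\log k+(m+1)b^2\right)\leqslant c\left(k\log^2k+\log n\,\log k\right).\qedhere
\]
\end{proof}

\section{Proofs of the main results}

For Theorem \ref{lower} we need a weighted Euclidean form of the Cassels--Montgomery lemma (compare \cite{montgomery} and \cite{BT}). We write $\widehat\nu(\xi)=\int e^{-2\pi i\xi\cdot x}d\nu(x)$.

\begin{lemma}\label{cassels}
Let $\varphi\in\mathcal C_c^\infty(\R^2)$ be nonnegative, let $z_1,\ldots,z_N\in\R^2$, and let $\nu=\sum_j\varphi(z_j)\delta_{z_j}-N\varphi\,dx$. Then, for $Q=[-Y,Y]\times[-X,X]$,
\[
\int_Q|\widehat\nu(\xi)|^2d\xi\geqslant\frac{XY}2\sum_j\varphi(z_j)^2-N^2\|\varphi\|_2^2 .
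\]
\end{lemma}

\begin{proof}
The function $\Phi(\xi)=(1-|\xi_1|/Y)_+(1-|\xi_2|/X)_+$ satisfies $0\leqslant\Phi\leqslant\chi_Q$, $\widehat\Phi\geqslant0$ and $\widehat\Phi(0)=XY$. If $T(\xi)=\sum_j\varphi(z_j)e^{-2\pi i\xi\cdot z_j}$, then
\[
\int_Q|T|^2\geqslant\sum_{j,l}\varphi(z_j)\varphi(z_l)\widehat\Phi(z_j-z_l)\geqslant XY\sum_j\varphi(z_j)^2 .
\]
Now use $|\widehat\nu|^2\geqslant\frac12|T|^2-N^2|\widehat\varphi|^2$ and Plancherel's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\mathcal P_N=\{z_j\}$, let $\mu=\sum_j\delta_{z_j}-N\chi_U\,dx$, and let $D=\sup_{R\in\mathcal R_\Omega}|\mu(R)|$. Fix a smooth radial bump $\varphi\geqslant0$, $\varphi\not\equiv0$, supported in the open disk of radius $1/4$ about the center of $U$. Let $\nu=\varphi\mu$.

For $\theta\in\Omega$ let $U_\theta$ be the square of side $1/2$ and direction $\theta$ concentric with $U$. It contains the support of $\varphi$ and lies in the interior of $U$. In coordinates parallel to its sides let $U_\theta(y)=\{x\in U_\theta:x_1\geqslant y_1,\ x_2\geqslant y_2\}$. For any closed rectangle $R\subset\R^2$ of direction $\theta$ we have
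\[
\nu(R)=\int_{U_\theta}\partial_1\partial_2\varphi(y)\,\mu\bigl(R\cap U_\theta(y)\bigr)\,dy .
\]
Each set $R\cap U_\theta(y)$ is empty, or belongs to $\mathcal R_\Omega$, or is a decreasing limit of members of $\mathcal R_\Omega$. Hence
\begin{equation}\label{local}
|\nu(R)|\leqslant cD .
\end{equation}
The same argument with $\varphi^2$ and $R=U_\theta$ gives $|\sum_j\varphi(z_j)^2-N\|\varphi\|_2^2|\leqslant cD$. If $D\geqslant c_1N$, the required bound is trivial. So we may assume that $\sum_j\varphi(z_j)^2\geqslant\frac12N\|\varphi\|_2^2$.

Let $R$ have direction $\theta$ and sides $a,b\leqslant1$. The function $t\mapsto\nu(R+t)$ is supported in a set of bounded area. By \eqref{local} and Plancherel's theorem, $\int|\widehat\nu|^2|\widehat\chi_R|^2\leqslant cD^2$. We average over $a,b\in(0,1)$, using
\[
\int_0^1\frac{\sin^2(\pi at)}{\pi^2t^2}\,da\geqslant\frac c{1+t^2}.
\]
With $\Theta=(\cos\theta,\sin\theta)$ and $\Theta^\perp=(-\sin\theta,\cos\theta)$ this gives
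\begin{equation}\label{onedirection}
\int_{\R^2}|\widehat\nu|^2w_\theta\leqslant cD^2,\qquad
w_\theta(\xi)=\frac1{\bigl(1+(\xi\cdot\Theta)^2\bigr)\bigl(1+(\xi\cdot\Theta^\perp)^2\bigr)} .
\end{equation}
By Fatou's lemma \eqref{onedirection} holds for every $\theta\in\overline\Omega$.

Rotate the coordinates so that $\theta_0=0$, and regard $\Omega$ as a periodic subset of $\R$. Let
\[
Y=\sqrt{8N\ell},\qquad X=Y/\ell,\qquad Q=[-Y,Y]\times[-X,X].
\]
Since $XY=8N$, Lemma \ref{cassels} yields
\begin{equation}\label{mass}
\int_Q|\widehat\nu|^2\geqslant N^2\|\varphi\|_2^2 .
\end{equation}
For $\phi\in\R$ let $\theta(\phi)$ be the point of $\overline\Omega$ nearest to $\phi$, the smaller one in case of a tie. Set
\[
\rho(\phi)=\frac Y{\ell+|\phi|},\qquad\delta(\phi)=\dist(\phi,\Omega)+\frac1{\rho(\phi)} .
\]
We claim that $Q$ fits under the following combination of the weights:
\begin{equation}\label{fit}
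\chi_Q(\xi)\leqslant c\int_\R\rho(\phi)^4\,\delta(\phi)\,w_{\theta(\phi)}(\xi)\,d\phi .
\end{equation}

Let $\xi=\pm|\xi|(-\sin\phi_0,\cos\phi_0)\in Q$ with $|\phi_0|\leqslant\pi/2$, and write $\rho_0=\rho(\phi_0)$, $\delta_0=\delta(\phi_0)$. Since $Y\geqslant\sqrt8$, we have $\rho_0\geqslant1$. Also $\rho_0\delta_0\geqslant1$. From $|\xi|\ell\leqslant\sqrt2\,Y$ and $|\xi||\phi_0|\leqslant\pi Y/2$ we get $|\xi|\leqslant3\rho_0$.

The function $\delta$ is $2$-Lipschitz, and $\delta_0\leqslant2(\ell+|\phi_0|)$ because $0\in\overline\Omega$. Hence, for $|\phi-\phi_0|\leqslant\delta_0/4$,
\[
\tfrac12\delta_0\leqslant\delta(\phi)\leqslant\tfrac32\delta_0,\qquad\rho(\phi)\geqslant\tfrac23\rho_0,\qquad|\theta(\phi)-\phi_0|\leqslant2\delta_0 .
\]
For $\theta=\theta(\phi)$ we then have $|\xi\cdot\Theta|\leqslant6\rho_0\delta_0$ and $|\xi\cdot\Theta^\perp|\leqslant3\rho_0$. So $w_\theta(\xi)\geqslant c\rho_0^{-4}\delta_0^{-2}$. The integrand in \eqref{fit} is therefore at least $c/\delta_0$ on an interval of length $\delta_0/2$, which proves the claim.

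Combining \eqref{mass}, \eqref{fit} and \eqref{onedirection}, we obtain
\[
N^2\leqslant cD^2\int_\R\rho^4\delta\,d\phi=cD^2\left(Y^4\mathcal I(\theta_0,\ell)+\frac{Y^3}{\ell^2}\right)=64cD^2N^2\left(\ell^2\mathcal I(\theta_0,\ell)+\frac1Y\right).
\]
Since $\mathcal P_N$ was arbitrary, \eqref{eqlower} follows.
\end{proof}

All the upper bounds use the same construction. For lattices, the passage to sawtooth sums is classical (see \cite[\S4]{BMPS1}). We reduce sets of real numbers modulo $1$ when they appear as arguments of $B$.

\begin{lemma}\label{grid}
Let $\Omega$ be not dense. There are a bounded set $\Sigma\subset\R$ and a constant $c\geqslant1$, depending only on $\Omega$, with the following properties. For every $\delta>0$,
\begin{equation}\label{slopes}
\NN(\Sigma,c\delta)\leqslant2\NN(\Omega,\delta)+2 .
\end{equation}
If $K,L\geqslant1$ are real numbers with $KL=N$, and $n$ is the power of $2$ with $2L\leqslant n<4L$, then
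\begin{equation}\label{eqgrid}
D_\Omega(N)\leqslant c\left(\frac KL+B\Bigl(\frac KL\Sigma\Bigr)\right).
\end{equation}
\end{lemma}

\begin{proof}
Choose a direction outside $\overline\Omega\cup\{0\}$. Take orthonormal coordinates $(x,y)$ with the $y$-axis in this direction and with $U\subset\{0<x<2\}$. Let $\Sigma$ be the set of slopes of the sides of $U$ and of the rectangles in $\mathcal R_\Omega$. These sides stay away from the vertical, so their slope is a bounded Lipschitz function of their angle modulo $\pi$. This gives \eqref{slopes}.

Let $E=(K/L)\Sigma$, choose $u$ with $B(E,u)\leqslant2B(E)$, and consider
\[
\mathcal X=\left\{\Bigl(\frac jL,\frac{m-u_j}K\Bigr):0\leqslant j<n,\ m\in\Z\right\}.
\]
Let $R\in\mathcal R_\Omega$ or $R=U$. Write its nonempty vertical sections as $[f_-(x),f_+(x)]$, and let $h=f_+-f_-$, extended by zero. If the $j$-th column meets $R$, the number of its points in $R$ is
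\[
Kh(j/L)-\psi\bigl(Kf_+(j/L)+u_j\bigr)+\psi\bigl(Kf_-(j/L)+u_j-0\bigr),
\]
where the last term is a left limit. Along one side of $R$ the numbers $Kf_\pm(j/L)$ have the form $\alpha j+\beta$ with $\alpha\in E$, and $j$ runs over an interval. So the terms containing $\psi$ add up to at most $4B(E,u)$ in absolute value.

Since $R$ has no vertical side, $h$ is continuous and piecewise linear on $\R$. Its derivative has at most four jumps, each of size at most $c$. The trapezoidal rule with step $1/L$ then has error at most $cL^{-2}$, that is,
\[
\Bigl|K\sum_jh(j/L)-N|R|\Bigr|\leqslant cK/L .
\]
Therefore $|\card(\mathcal X\cap R)-N|R||\leqslant c(K/L+B(E))$. The case $R=U$ shows that we obtain exactly $N$ points by adding to $\mathcal X\cap U$, or removing from it, at most this many points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
For a), take $K=N^{3/5}$ and $L=N^{2/5}$ in Lemma \ref{grid}. Since $\NN(\T,\delta)\leqslant1/\delta$, Proposition \ref{poly} with $s=M=1$ gives
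\[
B\Bigl(\frac KL\Sigma\Bigr)\leqslant B(\T)\leqslant c\sqrt n .
\]
Both terms in \eqref{eqgrid} are then at most $cN^{1/5}$.

For b), the hypothesis shows that $\overline\Omega$ has measure zero, so Lemma \ref{grid} applies. Take $K=L=N^{1/2}$. By \eqref{slopes}, the set $\Sigma$ reduced modulo $1$ satisfies the hypothesis of Proposition \ref{poly} with $M$ independent of $N$. Hence
\[
D_\Omega(N)\leqslant c\bigl(1+n^{s/(s+1)}\bigr)\leqslant cN^{s/(2s+2)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{interval}]
If $\theta_0$ is an interior point of $\Omega$, then $\mathcal I(\theta_0,\ell)$ is bounded uniformly in $\ell$. Theorem \ref{lower} with $\ell=N^{-1/5}$ gives the lower bound. Theorem \ref{upper} a) gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The gap between $m^{-\kappa}$ and $(m+1)^{-\kappa}$ is $\approx m^{-\kappa-1}$, and it equals $\delta$ in order of magnitude when $m\approx\delta^{-s}$. This gives $\NN(\Omega_s,\delta)\approx\delta^{-s}$, so the upper bounds follow from Theorem \ref{upper}. It also gives
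\[
\dist(\phi,\Omega_s)\leqslant c\min\{1,|\phi|^{1+1/\kappa}\}.
\]
Since $1/\kappa=s/(1-s)$, we obtain
\[
\ell^2\,\mathcal I(0,\ell)\leqslant c
\begin{cases}
\ell^{s/(1-s)}&\text{if }s<2/3,\\
\ell^2\log(2/\ell)&\text{if }s=2/3,\\
\ell^2&\text{if }s>2/3 .
\end{cases}
\]
In these three cases we apply Theorem \ref{lower} with, respectively,
\[
\ell=N^{-(1-s)/(1+s)},\qquad\ell=N^{-1/5}(\log N)^{-2/5},\qquad\ell=N^{-1/5}.
\]
Each choice gives $\ell^2\mathcal I(0,\ell)\leqslant c(N\ell)^{-1/2}$. Hence $D_{\Omega_s}(N)\geqslant c(N\ell)^{1/4}$, which is the stated lower bound in each case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
Take $K=L=N^{1/2}$ in Lemma \ref{grid}. By \eqref{slopes} there is a set $E$ of at most $2k$ points such that every point of $\Sigma$ is within $c/N$ of $E$. Let $u$ be given by Proposition \ref{finite} for $E$. Since $\psi(t)-t$ is nonincreasing,
\[
\psi(t+\eta)-2\eta\leqslant\psi(t')\leqslant\psi(t-\eta)+2\eta\qquad\text{whenever }|t'-t|\leqslant\eta .
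\]
With $\eta=cn/N$ this yields
\[
B(\Sigma,u)\leqslant B(E,u)+2cn^2/N\leqslant B(E,u)+32c .
\]
The theorem now follows from Proposition \ref{finite} and \eqref{eqgrid}.
\end{proof}

\end{document}
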